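\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\unr}{unr}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Bb}{\mathbb B}
\newcommand{\Hb}{\mathbb H}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Rc}{\mathcal R}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\dR}{\mathrm{dR}}
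\newcommand{\cris}{\mathrm{cris}}
\newcommand{\Xtri}{X_{\mathrm{tri}}}
\newcommand{\Ureg}{U^{\mathrm{reg}}}

\begin{document}

\title[Unitary completions of principal series]{Unitary completions of locally analytic principal series of $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a finite extension of $\Q_p$, with $p$ odd. We prove that a locally analytic principal series of $\GL_n(K)$ has a non-zero unitary Banach completion if and only if the inducing character satisfies Emerton's inequalities, and that the completion can then be chosen admissible. There is no restriction on $n$, on $K$, on the weight or on the size of the slope. The same inequalities describe which parameters of triangulations occur on the \'etale locus of the analytic Emerton--Gee stack, as the categorical $p$-adic local Langlands conjecture suggests.
\end{abstract}
\maketitle
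\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{Background}
Let $K/\Q_p$ be an extension of degree $d$ with uniformizer $\varpi$, and set $G=\GL_n(K)$. Let $T$ be the diagonal torus and $\bar B$ the lower triangular Borel subgroup. For a finite extension $E/\Q_p$ and a continuous character $\chi=(\chi_1,\dots,\chi_n)\colon T\to E^\times$, the \emph{locally analytic principal series} is
\[
I(\chi)=\{f\colon G\to E\text{ locally $\Q_p$-analytic}\mid f(bg)=\chi(b)f(g)\text{ for }b\in\bar B\}.
\]
A \emph{unitary completion} of $I(\chi)$ is a unitary Banach representation of $G$ receiving a continuous $G$-map from $I(\chi)$ with dense image. Emerton \cite{Eme05} observed that a non-zero one can exist only if
\begin{equation}\label{eq:slope}
v_p\bigl((\chi_1\cdots\chi_i)(\varpi)\bigr)\geq0\quad(1\leq i\leq n),\qquad\text{with equality for }i=n.
\end{equation}
When \eqref{eq:slope} holds, we say that $\chi$ has \emph{non-negative slope}.

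\begin{question}\label{q}
If $\chi$ has non-negative slope, does $I(\chi)$ have a non-zero unitary completion? Does it have an admissible one?
\end{question}

For unitary $\chi$, continuous induction gives the answer. For $\GL_2(\Q_p)$, the construction of these completions by Berger--Breuil \cite{BB10} and Colmez \cite{Col10} was a starting point of the $p$-adic local Langlands correspondence; see \cite{SW26} for a recent account. For $\GL_n(K)$, the closest published result concerns the locally algebraic analogue of Question \ref{q}, which is the Breuil--Schneider conjecture \cite{BS07}. In \cite{CEG16} it is proved for $p\nmid2n$ and generic potentially diagonalizable parameters of regular weight.

Question \ref{q} is also a basic test of the categorical conjecture of Emerton, Gee and Hellmann \cite[Conjecture 6.2.4]{EGH25}. That conjecture attaches to locally analytic representations sheaves on the stack of $(\varphi,\Gamma_K)$-modules over the Robba ring, which Mikami \cite{Mik26} has shown to be a normal rigid analytic Artin stack. Up to normalization, the sheaf attached to $I(\chi)$ should be supported on the modules having a possibly degenerate triangulation with parameter
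\[
\delta_\chi=(\chi_1,\chi_2\varepsilon^{-1},\dots,\chi_n\varepsilon^{1-n}),
\]
where $\varepsilon$ is the cyclotomic character. Unitary representations should correspond to the \'etale locus, that is, to Galois representations. One therefore expects a non-zero completion exactly when this support meets the \'etale locus.

\subsection{Statements of the main results}
Let $\Xtri(\bar\rho)$ be the trianguline variety of a residual representation $\bar\rho$ of $G_K$ (see Section \ref{s:prelim}). Our main theorem answers Question \ref{q} and confirms the expectation above.

\begin{theorem}\label{thm:main}
Let $p$ be odd. For a continuous character $\chi\colon T\to E^\times$, the following are equivalent.
\begin{enumerate}
\item The character $\chi$ has non-negative slope.
\item $I(\chi)$ has a non-zero unitary completion.
\item $I(\chi)$ has a non-zero admissible unitary completion.
\item For some $\bar\rho$, the variety $\Xtri(\bar\rho)$ has a point with parameter $\delta_\chi$.
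\end{enumerate}
\end{theorem}

In particular, a topologically irreducible $I(\chi)$ carries a continuous $G$-invariant norm if and only if \eqref{eq:slope} holds.

The main implication is $(1)\Rightarrow(3)$. When the weight of $\chi$ is generic, we construct a Galois representation $\rho$ with a triangulation of parameter $\delta_\chi$, and we find $I(\chi)$ in the Banach representation attached to $\rho$ by patching. We then reach every $\chi$ by a limit argument.

Since the weight need not be anywhere near a classical weight, we must know that the component of $\Xtri(\bar\rho)$ through $(\rho,\delta_\chi)$ is seen by patching. For this we use the following two Galois-theoretic statements. We know of no published source for them, so we prove them in full.

\begin{theorem}\label{thm:pd}
A crystalline representation of $G_K$ with regular Hodge--Tate weights is potentially diagonalizable.
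\end{theorem}

\begin{theorem}\label{thm:crys}
Every irreducible component of $\Xtri(\bar\rho)$ contains a good crystalline point (Definition \ref{def:good}).
\end{theorem}

The notion in Theorem \ref{thm:pd} was introduced in \cite{BLGGT}; see \cite{BLL26} for recent cases of small weight. We first deform the Kisin module to a diagonal one while ignoring the monodromy condition. This step uses Kisin varieties \cite{Kis09} and splitting models \cite{PR05}. As in \cite{GL12}, it yields a family of $B_\dR^+$-lattices which need not come from filtrations. We then use Colmez's theorem that $\bar K$ is dense in $B_\dR^+$ to replace them by lattices which do come from filtrations over a finite extension.

For Theorem \ref{thm:crys}, we show that trianguline representations of bounded weight lie, modulo $p$, in a fixed infinitesimal neighborhood of the reduced Emerton--Gee stack. The dimension of that stack then makes $\Xtri(\bar\rho)$ finite over a Fredholm hypersurface, as happens for the eigencurve \cite{CM98}.

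\begin{remark}
We do not construct the functor of \cite{EGH25}, and we do not claim that our completions are independent of the global choices made in patching. The case $p=2$ is not treated.
\end{remark}

\subsection{Outline of the paper}
Section \ref{s:prelim} recalls the trianguline variety and the patched module, and treats generic parameters. Sections \ref{s:pd} and \ref{s:crys} prove Theorems \ref{thm:pd} and \ref{thm:crys}; they are independent of each other. Section \ref{s:main} proves Theorem \ref{thm:main}.

\subsection{Convention}
\begin{itemize}
\item The prime $p$ is odd. The residue field $k$ of $K$ has $q$ elements, and $K_0=W(k)[1/p]$.
\item The field $E$ has ring of integers $\Oc$, uniformizer $\varpi_E$ and residue field $\F$. It contains all embeddings $\sigma$ of $K$, and we enlarge it freely. This does not affect Theorem \ref{thm:main}.
\item Points of rigid spaces are classical points.
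\item $\Rc$ is the Robba ring, and $\Rc(\delta)$ is the rank one module of \cite[Construction 6.2.4]{KPX14}. For $\mathbf k=(k_\sigma)$ we write $x^{\mathbf k}=\prod_\sigma\sigma^{k_\sigma}$, a character of $K^\times$. The unramified character sending $\varpi$ to $\alpha$ is $\unr(\alpha)$.
\item $N_0\subset\GL_n(\Oc_K)$ is the group of upper unipotent matrices, and $T^+=\{s\in T\mid sN_0s^{-1}\subset N_0\}$.
\end{itemize}

\section{Preliminaries}\label{s:prelim}

\subsection{The trianguline variety}
Let $\bar\rho\colon G_K\to\GL_n(\F)$ be continuous, with framed deformation ring $R$. Let $\mathcal T$ and $\mathcal W$ be the rigid spaces of characters of $K^\times$ and $\Oc_K^\times$. The \emph{weight} of $\delta\in\mathcal T^n$ is its image in $\mathcal W^n$. We call $\delta$ \emph{regular} if no $\delta_i/\delta_j$ with $i\neq j$ equals $x^{-\mathbf k}$ or $\varepsilon x^{\mathbf k}$ with $\mathbf k\geq0$. We call it \emph{generic} if no such $\delta_i/\delta_j$ has an integral Sen weight at any embedding.

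Let $\Ureg\subset(\Spf R)^\rig\times\mathcal T^n$ be the set of pairs $(\rho,\delta)$ such that $\delta$ is regular and $D_\rig(\rho)$ has a filtration $0=D_0\subset\dots\subset D_n$ with $D_i/D_{i-1}\cong\Rc(\delta_i)$. Its Zariski closure is $\Xtri(\bar\rho)$. By \cite[Th\'eor\`eme 2.6]{BHS17}, $\Xtri(\bar\rho)$ is equidimensional of dimension $n^2+dn(n+1)/2$, and $\Ureg$ is a smooth, dense, Zariski open subspace. In particular, the points of $\Ureg$ are dense for the $p$-adic topology.

\begin{definition}\label{def:good}
A point $(\rho,\delta)\in\Ureg$ is \emph{good crystalline} if $\rho$ is crystalline and $\delta_i=x^{\mathbf k_i}\unr(\alpha_i)$, where $k_{1,\sigma}>\dots>k_{n,\sigma}$ for all $\sigma$ and $\alpha_i/\alpha_j\notin\{1,q\}$ for $i\neq j$.
\end{definition}

\begin{lemma}\label{lem:slope}
The parameter of every point of $\Xtri(\bar\rho)$ has non-negative slope.
\end{lemma}
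\begin{proof}
An \'etale module has degree zero and its submodules have non-negative degree. This proves the claim on $\Ureg$. The valuations $v_p(\delta_i(\varpi))$ are locally constant, so the claim follows by density.
\end{proof}

\begin{proposition}\label{prop:exist}
Let $\delta\in\mathcal T^n(E)$ be generic of non-negative slope. Then there is $\rho\colon G_K\to\GL_n(\Oc)$ with $(\rho,\delta)\in\Ureg$.
\end{proposition}
\begin{proof}
For $i\neq j$ we have $H^2(\Rc(\delta_i/\delta_j))=0$ and $H^1(\Rc(\delta_i/\delta_j))\neq0$ by \cite[Proposition 6.2.8]{KPX14}. Hence we can construct inductively a filtered module $D=D_n$ with parameter $\delta$ in which every $D_i/D_{i-2}$ is non-split.

Let $D'\subset D$ be a saturated submodule with the induced filtration. By \cite[Corollary 6.2.9]{KPX14}, a non-zero $\gr_iD'\subset\Rc(\delta_i)$ has the form $\Rc(x^{\mathbf k}\delta_i)$. The Sen weights of $D'$ occur among those of $D$, so genericity forces $\mathbf k=0$. If $\gr_iD'\neq0$ and $\gr_{i-1}D'=0$, then $D'\cap D_i$ would split $D_i/D_{i-2}$. Therefore $D'$ is one of the $D_i$.

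By \eqref{eq:slope}, $D$ is semistable of degree zero. It is \'etale by \cite{Ked08}, so $D=D_\rig(\rho)$ for some $\rho$.
\end{proof}

\subsection{Patching and adjunction}
A \emph{$\chi$-eigenvector} in a Banach representation of $G$ is a non-zero locally analytic vector $v$, fixed by $N_0$, such that
\[
\sum_{\nu\in N_0/sN_0s^{-1}}\nu sv=\chi(s)v\qquad(s\in T^+).
\]
We use the following two known results.

\begin{theorem}\label{thm:patch}
Assume $p\nmid2n$ and fix $\bar\rho$. After enlarging $E$, there are a complete noetherian local $\Oc$-algebra $R'$ and a unitary Banach representation $\Pi_\infty$ of $G$, with a commuting action of $R_\infty=R\hat\otimes R'$, having the following properties.
\begin{enumerate}
\item The dual of the unit ball $\Pi_\infty^\circ$ is finitely generated over $R_\infty[[\GL_n(\Oc_K)]]$. In particular, the eigenspace $\Pi(\rho,y)$ at a point $(\rho,y)$ of $(\Spf R)^\rig\times(\Spf R')^\rig$ is admissible.
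\item The triples $(\rho,\delta_\chi,y)$ such that $\Pi(\rho,y)$ contains a $\chi$-eigenvector form a union $X_\infty$ of irreducible components of $\Xtri(\bar\rho)\times(\Spf R')^\rig$.
\item If $(\rho,\delta)$ is good crystalline and $\rho$ is potentially diagonalizable, then $(\rho,\delta,y)\in X_\infty$ for some $y$.
\end{enumerate}
\end{theorem}

The construction and (1) are in \cite[\S2]{CEG16}; the potentially diagonalizable lift of $\bar\rho$ needed there exists by \cite[Theorem 6.4.4]{EG23}. Part (2) is \cite[Th\'eor\`eme 3.21]{BHS17}; see \cite[\S4.1]{Din19} for this version with one place above $p$. For (3), the proof of \cite[Corollary 5.4]{CEG16} shows that $\rho$ lies on an automorphic component. By \cite[Theorem 4.35]{CEG16}, some $\Pi(\rho,y)$ then contains the locally algebraic principal series attached to $\rho$, which contains the required eigenvector.

\begin{theorem}\label{thm:adj}
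If $\chi$ is generic and an admissible Banach representation $\Pi$ contains a $\chi$-eigenvector, then there is a non-zero continuous $G$-map $I(\chi)\to\Pi$.
\end{theorem}

This is a special case of \cite[Theorem 0.13]{Eme07}; see also \cite{BCh18}. Indeed, the Verma module attached to $\chi$ is irreducible. So the condition of being balanced is automatic, and the subrepresentation of $I(\chi)$ considered there is all of $I(\chi)$.

\section{Crystalline representations after base change}\label{s:pd}

In this section we prove Theorem \ref{thm:pd}. Two crystalline representations are \emph{potentially connected} if, over some finite extension of $K$, they lie on one geometrically irreducible component of a crystalline lifting ring. By \cite[\S1.4]{BLGGT}, this is an equivalence relation which does not depend on lattices and is compatible with twists and direct sums. Moreover, every crystalline representation is potentially connected to its semisimplification. \emph{Potentially diagonalizable} means potentially connected to a sum of crystalline characters. We may therefore assume that $\rho$ is absolutely irreducible and $n\geq2$.

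\subsection{Kisin modules}
Write $q=p^f$ and $\varphi_q=\varphi^f$. After a twist, $\rho=V_\cris(D^\vee)$ for a filtered $\varphi$-module $D$ with jumps in $[0,h]$. For $0<i<n$, let $m_{i,\sigma}$ be the sum of the $i$ smallest jumps at $\sigma$. Any $i$ eigenvalues $\alpha_1,\dots,\alpha_i$ of $\varphi_q$ satisfy
\begin{equation}\label{eq:NH}
v_p(\alpha_1\cdots\alpha_i)>v_p(\varpi)\sum_\sigma m_{i,\sigma}.
\end{equation}
Indeed, weak admissibility gives $\geq$, and equality would produce a proper weakly admissible submodule. A finite extension of $K$ multiplies both sides by its residue degree. From now on we retain only \eqref{eq:NH}, and we enlarge $K$ so that $\bar\rho$ is trivial.

Fix $K_0\subset E$. Let $Q(u)\in W(k)[u]$ be the minimal polynomial of $\varpi$, and set
\[
P(u)=\prod_{j=0}^{f-1}\varphi^j(Q)=\prod_c(u-c),
\]
where $\varphi(u)=u^p$. The roots $c$ are distinct, and we assume that they lie in $\Oc$. Consider the Kisin module of a lattice in $\rho$ \cite{Kis06}. Its component at $K_0\subset E$ is free over $\Oc[[u]]$. Let $\Phi$ be the matrix of $\varphi_q$ on it.

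Each root $c$ of $\varphi^j(Q)$ determines an embedding $\sigma$ with $\sigma(\varpi)=c^{p^j}$. Let $\mu_c\in\Z^n$ be the decreasing list of jumps at $\sigma$. Set $\mu=\sum_c\mu_c$, and let $m_i$ be the sum of the $i$ smallest entries of $\mu$. Writing a bar for reduction modulo $\varpi_E$, we have:
\begin{enumerate}
\item[(K1)] $\det\Phi$ divides a power of $P$, and the elementary divisors of $\Phi$ at each $c$ are $(u-c)^{\mu_c}$;
\item[(K2)] $\bar\Phi=g^{-1}\varphi_q(g)$ for some $g\in\GL_n(\F((u)))$;
\item[(K3)] for $0<i<n$, the matrix $u^{-m_i}\wedge^i\bar\Phi$ is integral and nilpotent modulo $u$.
\end{enumerate}
Here (K2) expresses the triviality of $\bar\rho$. For (K3), divide $\wedge^i\Phi$ by the powers of the $u-c$ given by (K1), put $u=0$, and use \eqref{eq:NH}.

We say that a matrix over $\Oc[[u]]$ \emph{has type $(\mu_c)$} if it satisfies (K1). For each $c$, write $\mu_c=\sum_{j\geq1}\omega_{a(c,j)}$, where $\omega_a=(1^a,0^{n-a})$ and $a(c,j)$ counts the entries of $\mu_c$ which are at least $j$. List the pairs $(c,a(c,j))$ with $a(c,j)>0$ as $(c_1,a_1),\dots,(c_m,a_m)$, grouping them by $c$ and then ordering by $j$. For a tuple $\mathbf b=(b_0,\dots,b_m)$ in $\GL_n(S[[u]])$, with $S$ an $\Oc$-algebra, set
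\[
\Phi(\mathbf b)=b_0\,(u-c_1)^{\omega_{a_1}}\,b_1\cdots(u-c_m)^{\omega_{a_m}}\,b_m.
\]
Note that $P^h\Phi(\mathbf b)^{-1}$ is integral.

\begin{lemma}\label{lem:factor}
Every matrix of type $(\mu_c)$ equals $\Phi(\mathbf b)$ for a tuple over $\Oc$. Every tuple over $\F$ lifts to a tuple $\mathbf b$ over $\Oc$ such that $\Phi(\mathbf b)$ has type $(\mu_c)$.
\end{lemma}
\begin{proof}
The cokernel of such a matrix is finite free over $\Oc$. Filter each primary part of its generic fiber by the powers of $u-c$, and intersect with the cokernel. The graded pieces are $(\Oc[u]/(u-c_i))^{a_i}$, which gives the factorization.

Having type $(\mu_c)$ is a Zariski open condition on finitely many Taylor coefficients of the $b_i$ at the points $c$. It holds when all $b_i=1$. The lifts of a given tuple are Zariski dense in the space of these coefficients, so one of them satisfies the condition.
\end{proof}

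\subsection{Connecting $\Phi$ to a diagonal matrix}

\begin{definition}
A \emph{path} consists of the following data.
\begin{itemize}
\item A smooth affine $p$-adic formal curve $\Spf A^\circ$ over $\Oc$ with geometrically connected special fiber $\Spec\bar A$.
\item A tuple $\mathbf b$ over $A^\circ$ with $\overline{\Phi(\mathbf b)}=g^{-1}\varphi_q(g)$ for some $g\in\GL_n(\bar A((u)))$.
\item Two $\Oc$-points at which $\Phi(\mathbf b)$ has type $(\mu_c)$.
\end{itemize}
Here $\varphi_q$ acts trivially on $A^\circ$. We say that the path joins the two values of $\Phi(\mathbf b)$.
\end{definition}

For $l\geq1$ we may replace $P(u)$ and $\Phi(u)$ by $P(u^l)$ and $\Phi(u^l)$. Each $c$ is then replaced by its $l$-th roots, all with the same $\mu_c$, and $\mu$ becomes $l\mu$.

\begin{proposition}\label{prop:paths}
After such a replacement, and after enlarging $E$, the matrix $\Phi$ is joined to a diagonal matrix by a finite chain of paths.
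\end{proposition}
\begin{proof}
Let $\mathcal K_\mu$ be the variety of lattices $\Lambda\subset\bar\F_p((u))^n$ such that $\varphi_q^*\Lambda\subset\Lambda$ has relative position at most $\mu$. It is closed in the affine Grassmannian. It is bounded because $\varphi_q^*$ multiplies the position relative to the standard lattice $\Lambda_0$ by $q$. So it is projective, and (K2) gives a point $g\Lambda_0$ of it.

\emph{Step 1.} The diagonal torus acts on $\mathcal K_\mu$, so the connected component of $g\Lambda_0$ contains a fixed point $u^\nu\Lambda_0$. The characteristic polynomial of $u^{-m_i}\wedge^i\varphi_q$ on $\wedge^i\Lambda/u$ is regular on $\mathcal K_\mu$, hence constant on this component. By (K3), every sum of $i$ entries of $(q-1)\nu$ exceeds $m_i$. Thus $(q-1)\nu$ lies in the relative interior of the convex hull $C$ of $S_n\mu$. So does the center $\mu^\diamond$ of $C$.

\emph{Step 2.} Take $l$ divisible by $n!(q-1)$, and put $\nu'=l\mu^\diamond/(q-1)\in\Z^n$. The substitution $u\mapsto u^l$ maps $\mathcal K_\mu$ to $\mathcal K_{l\mu}$. We claim that $u^{l\nu}\Lambda_0$ and $u^{\nu'}\Lambda_0$ lie in one connected component when $l$ is large.

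Join $l\nu$ to $\nu'$ by integral points $\nu_j$, at distance $O(1)$ from the segment between them, with consecutive differences being roots. Then $u^{\nu_j}\Lambda_0$ and $u^{\nu_{j+1}}\Lambda_0$ lie on a projective line of lattices between $u^{\nu_j+1}\Lambda_0$ and $u^{\nu_j-1}\Lambda_0$. For $\Lambda$ on this line, the relative position of $\varphi_q^*\Lambda$ has the same sum as $(q-1)\nu_j$. After reordering, it differs from $(q-1)\nu_j$ by at most $q+1$ in each entry. By Step 1, the distance from $(q-1)\nu_j$ to the boundary of $lC$ grows linearly in $l$. Hence the whole line lies in $\mathcal K_{l\mu}$, and the claim follows.

Among the $l$-th roots $c'$ of each $c$, distribute permutations $w_{c'}\in S_n$ so that each occurs equally often. The diagonal matrix $\Phi'=\prod_{c'}(u-c')^{w_{c'}\mu_{c'}}$ has the required type. It satisfies (K2) with $g=u^{\nu'}$. We now make the replacement and drop $l$ from the notation.

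\emph{Step 3.} Let $\widetilde{\mathcal K}$ be the variety of chains $\Lambda=\Lambda^0\supset\dots\supset\Lambda^m=\varphi_q^*\Lambda$ in which $\Lambda^{i-1}/\Lambda^i$ is killed by $u$ and has dimension $a_i$. The fibers of the proper map $\widetilde{\mathcal K}\to\mathcal K_\mu$ are fibers of a birational convolution map onto a Schubert variety. Schubert varieties are normal \cite{Fal03}, so these fibers are connected and non-empty.

A pair $(g,\bar{\mathbf b})$ with $\varphi_q(g)=g\Phi(\bar{\mathbf b})$ defines a point of $\widetilde{\mathcal K}$. By Lemma \ref{lem:factor} and Step 2, the matrices $\Phi$ and $\Phi'$ give two points in the same connected component. Join them by a chain of smooth connected curves.

Zariski locally, a family of chains comes from a pair $(g,\bar{\mathbf b})$, by choosing adapted bases. Two pairs defining the same point differ by changes of adapted bases. These form the unit group of an $\bar\F_p$-algebra, so linear interpolation joins the two pairs over an open subset of $\mathbb A^1$. We obtain a chain of families $(g,\bar{\mathbf b})$ over smooth connected affine curves, each with two distinct marked points, which agree at the junctions.

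At each junction choose a lift as in Lemma \ref{lem:factor}, using the tuples of $\Phi$ and $\Phi'$ at the two ends. Lift each curve to $A^\circ$, and lift its marked points. The map $A^\circ\to\bar A\times_{\F^2}\Oc^2$ is surjective, so $\bar{\mathbf b}$ lifts with the prescribed values at these points.
\end{proof}

\subsection{Period matrices}
We send $u$ to $[\varpi^\flat]^{1/l}\in A_{\inf}$. Let $\Bb=\varphi^f(B_{\max}^+)$, with the Banach structure transported from $B_{\max}^+$. For an affinoid $E$-algebra $A$, set
\[
\Bb_A=\Bb\hat\otimes_{K_0}A,\qquad B^+_A=\varprojlim_j\,(B_\dR^+/t^j)\hat\otimes_{\Q_p}A.
\]
The ring $B_A^+$ decomposes according to the $f$ embeddings of $K_0$. The maps $\varphi^{-j}\otimes1$, for $0\leq j<f$, define a $G_K$-equivariant map $\iota\colon\Bb_A\to B_A^+$. Since $(t^{-j}\Bb)^{\varphi_q=1}=(t^{-j}\Bb)^{\varphi=1}\otimes_{\Q_p}K_0$, the fundamental exact sequence gives, for every $j\geq0$, an exact sequence
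\begin{equation}\label{eq:fund}
0\to A\to(t^{-j}\Bb_A)^{\varphi_q=1}\xrightarrow{\ \iota\ }t^{-j}B_A^+/B_A^+\to0.
\end{equation}

The element $\iota(P)$ generates $tB_E^+$. Hence, on each local factor of $B_E^+$, exactly one $\iota(u-c)$ is a uniformizer and the others are units. Let $\Delta$ be the diagonal matrix over $B_E^+$ which equals $t^{\mu_c}$ on that factor.

\begin{definition}
A \emph{period datum} over $A$ is a triple $F\in\GL_n(A)$, $Y\in M_n(\Bb_A)$, $g\in\GL_n(B_A^+)$ such that
\[
\varphi_q(Y)=YF,\qquad t^hY^{-1}\in M_n(\Bb_A),
\]
and the rows of $\iota(Y)$ and of $\Delta g$ span the same lattice $\mathcal L\subset(B_A^+)^n$.
\end{definition}

\begin{proposition}\label{prop:period}
Consider a path, and put $A=A^\circ[1/p]$ and $\Psi=\Phi(\mathbf b)$. Zariski locally on the locus in $\Sp A$ where $\Psi$ has type $(\mu_c)$, there is a period datum with $F=\Psi(0)$. Its lattice $\mathcal L$ at a point depends only on the value of $\Psi$ there. Moreover:
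\begin{enumerate}
\item If that value is diagonal, then $F$ is diagonal and $\mathcal L$ is spanned by the rows of a diagonal matrix.
\item If that value is $\Phi$, then $\mathcal L=\mathrm{Fil}^0(B_\dR\otimes_{K_0}D^\vee)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\mathbb A$ be the $(p,u)$-adic completion of $A_{\inf}\otimes_{W(k)}A^\circ$, and let $\mathbb A'$ be the $p$-adic completion of $\mathbb A[1/u]$. A $k$-basis of $\bar A$ identifies $\mathbb A'/\varpi_E$ with a completed direct sum of copies of $\mathbb C_p^\flat$. Thus $\varphi_q-1$ is surjective on it. Starting from the residual trivialization, successive approximation gives $X\in\GL_n(\mathbb A')$ with $\varphi_q(X)=X\Psi$.

If a row $x$ over $\mathbb A'/\varpi_E$ has $\varphi_q(x)-x\Psi$ integral, then $x$ is integral, because $\varphi_q$ multiplies valuations by $q$. By induction on powers of $\varpi_E$, we get $X\in M_n(\mathbb A)$. Choose $\mathfrak t\in A_{\inf}$, non-zero modulo $p$, with $\varphi(\mathfrak t)=Q([\varpi^\flat])\mathfrak t$. Then $\varphi_q(\mathfrak t)=P\mathfrak t$. The same argument, applied to $P^h\Psi^{-1}$, gives $\mathfrak t^hX^{-1}\in M_n(\mathbb A)$.

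Next we use Dwork's trick. The limits
\[
\xi=\lim_{j\to\infty}\Psi\varphi_q(\Psi)\cdots\varphi_q^{j-1}(\Psi)F^{-j},\qquad
\lambda=\prod_{j\geq0}\varphi_q^j\bigl(P/P(0)\bigr)
\]
exist on the open unit disc over $A$, since $\varphi_q^j(\Psi)-F$ is divisible by $u^{q^j}$. Likewise $\lambda^h\xi^{-1}$ is holomorphic. We have $\Psi\varphi_q(\xi)=\xi F$.

The element $\mathfrak t\lambda$ satisfies $\varphi(\mathfrak t\lambda)=Q(0)\mathfrak t\lambda$ and lies in $tB_\dR^+$. Hence it lies in $W(\bar k)[1/p]^\times t$. So $Y=X\xi$ satisfies the first two conditions on a period datum.

Since $\iota(P)$ generates $tB_E^+$, the elements $\iota(\mathfrak t)$ and $\iota(\varphi_q\lambda)$ are units. Thus $\iota(X)$ and $\iota(\varphi_q\xi)$ are invertible. The rows of $\iota(Y)$ therefore span the same lattice as those of
\[
\iota(\xi)=\iota(\Psi)\,\iota(\varphi_q\xi)F^{-1}.
\]
This lattice depends only on $\Psi$. Since $A$ is reduced, $\Psi$ has Smith normal form $(u-c)^{\mu_c}$ over $A[[u-c]]$, Zariski locally on the locus in question. This gives $g$.

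Part (1) is clear. For (2), the matrix $\xi$ is the unique $\varphi_q$-equivariant lift of the identity modulo $u$. So it describes the inclusion of $D$ in Kisin's module $\mathcal M(D)$, which is the Kisin module extended to the open disc. By construction \cite[\S1.2]{Kis06}, we have $\mathcal M(D)\otimes B_\dR^+=\mathrm{Fil}^0(B_\dR\otimes_{K_0}D)$. Identify the components of $D$ by the powers $\varphi^{-j}$ and take duals to obtain (2).
\end{proof}

\subsection{Approximation by filtrations}
Let $K'/K$ be a finite extension containing all conjugates of $E$. For $F\in\GL_n(E)$ and $g\in\GL_n(K'\otimes_{\Q_p}E)$, set
\[
V(F,g)=\{y\in\Bb_E[1/t]^n\mid\varphi_q(y)=yF,\ \iota(y)\in(B_E^+)^n\Delta g\}.
\]
This is $V_\cris$ of a filtered $\varphi$-module over $K'$ whose Hodge type is given by $\Delta$. If $\dim_EV(F,g)=n$, then that module is admissible. Indeed, the associated bundle on the Fargues--Fontaine curve has a space of sections of dimension equal to its rank, so it is trivial \cite{FF18}.

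\begin{lemma}\label{lem:perturb}
Let $(F,Y,g)$ be a period datum over $A$. Suppose that $g'\in M_n(K'\otimes_{\Q_p}A)$ is sufficiently close to $g$ in $M_n(B_A^+/t^h)$, the required closeness being independent of $K'$. Then there is a continuous representation $G_{K'}\to\GL_n(A)$ whose value at every point $x$ is the crystalline representation $V(F(x),g'(x))$.
\end{lemma}
\begin{proof}
The group $G_K$ acts continuously on the Banach $A$-module
\[
H=\{y\in t^{-h}\Bb_A^n\mid\varphi_q(y)=yF,\ \iota(y)\in(B_A^+)^n\}.
\]
Put $W=(B_A^+)^n/(B_A^+)^n\Delta$, and define $\pi_g\colon H\to W$ by $\pi_g(y)=\iota(y)g^{-1}$. We claim that
\[
0\to A^n\xrightarrow{\ Y\ }H\xrightarrow{\ \pi_g\ }W\to0
\]
is exact. If $\pi_g(y)=0$, then $yY^{-1}\in A^n$ by \eqref{eq:fund} with $j=2h$. Given $w\in(B_A^+)^n$, the sequence \eqref{eq:fund} with $j=h$ gives a $\varphi_q$-invariant row $z$ with $\iota(z)\equiv w\,\iota(Y)^{-1}$ modulo $B_A^+$. Then $zY\in H$ and $\iota(zY)\equiv w$ modulo $\mathcal L$. This proves the claim.

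The module $W$ is obtained from an $E$-Banach space by extension of scalars, so $\pi_g$ has a continuous $A$-linear section $s$. In particular, the formation of $H$ commutes with specialization. For $g'$ close to $g$, the matrix $g'$ and the operator $\pi_{g'}s$ are invertible. Hence $\Ker\pi_{g'}$ is a direct summand of $H$ isomorphic to $A^n$, and its formation commutes with specialization. It is stable under $G_{K'}$, because the lattice $(B_A^+)^n\Delta g'$ is.

Finally, let $y\in V(F(x),g'(x))$. Then $yY(x)^{-1}$ is $\varphi_q$-invariant, and its image under $\iota$ has poles of order at most $h$. So $y\in t^{-h}\Bb_{k(x)}^n$. Thus $V(F(x),g'(x))$ is the fiber of $\Ker\pi_{g'}$ at $x$, and it has dimension $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pd}]
On each path of Proposition \ref{prop:paths}, the locus of type $(\mu_c)$ is the complement of finitely many points in a smooth connected curve, so it is connected. Proposition \ref{prop:period} therefore gives a finite chain of period data over smooth connected affinoid curves, each with two distinct marked points, such that $(F,\mathcal L)$ agrees at the junctions. At each end, $\mathcal L$ can be defined by a matrix $g$ over $\bar K\otimes E$. The corresponding $V(F,g)$ is $\rho$ at one end and a sum of crystalline characters at the other.

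We can arrange that $g$ itself agrees at the junctions and takes these two values at the ends. Indeed, suppose that $g_0$ and $g_1$ define the same lattice. Then $(1-z)g_0+zg_1$ also defines it wherever this matrix is invertible. It is invertible on some connected affinoid in $\mathbb A^1$ containing $0$ and $1$. We insert this affinoid, with constant $F$ and $Y$, into the chain.

By \cite{Col12}, $\bar K$ is dense in $B_\dR^+/t^h$. So on each curve $\Sp A$ we can approximate $g$ by some $g'\in M_n(\bar K\otimes A)$. We correct $g'$ by small multiples of functions separating the two marked points. In this way the approximations agree at the junctions and are exact at the ends.

Lemma \ref{lem:perturb} now gives a chain of families $G_{K'}\to\GL_n(A)$ of crystalline representations with fixed weights. After enlarging $K'$, each takes values in $1+pM_n(A^\circ)$. It then defines a map to the domain $A$ from a crystalline lifting ring \cite{Kis08} of the trivial representation. So its two marked values lie on one component, and the theorem follows.
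\end{proof}

\section{Crystalline points on the trianguline variety}\label{s:crys}

In this section we prove Theorem \ref{thm:crys}. Let $\mathcal X_n$ be the formal Emerton--Gee stack, and set $a=n^2+dn(n-1)/2$. The reduced stack $\mathcal X_{n,\mathrm{red}}$ has dimension $dn(n-1)/2$, and $\Spf R\to\mathcal X_n$ is versal \cite[Theorem 5.5.12, Proposition 3.6.3]{EG23}. Let $J\subset R$ be the ideal of the pullback of $\mathcal X_{n,\mathrm{red}}$. The framing adds $n^2$ to the dimension, as in the proof of \cite[Theorem 4.8.14]{EG23}. Therefore
\begin{equation}\label{eq:dim}
\dim R/J\leq a.
\end{equation}

\subsection{Bounded representations modulo $p$}
Let $L/K$ be a finite Galois extension containing $\mu_p$, with $L_\infty=L(\mu_{p^\infty})$ totally ramified over $L$. Let $\gamma$ generate $\Gamma_L\cong\Z_p$. Let $\mathbf E_L\subset\mathbb C_p^\flat$ be the field of norms, with ring of integers $\mathbf E_L^+$. Write $\Oc^\flat=\Oc_{\mathbb C_p^\flat}$ and $\bar\pi=\epsilon-1$, where $\epsilon=(1,\zeta_p,\dots)$.

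For a finite $\F_p[G_K]$-module $M$, let $D(M)\subset M\otimes_{\F_p}\mathbb C_p^\flat$ be its $(\varphi,\Gamma_L)$-module over $\mathbf E_L$. Put $D^+(M)=D(M)\cap(M\otimes\Oc^\flat)$.

\begin{definition}
We say that $M$ is \emph{$h$-bounded} if there is an $\mathbf E_L^+$-lattice $\mathfrak M\subset D(M)$ with
\[
\bar\pi^h(M\otimes\Oc^\flat)\subset\mathfrak M\otimes_{\mathbf E_L^+}\Oc^\flat\subset M\otimes\Oc^\flat,\qquad(\gamma^{p^h}-1)\mathfrak M\subset\bar\pi\mathfrak M.
\]
\end{definition}

This property passes to submodules, quotients and finite direct sums. It implies $\bar\pi^hD^+(M)\subset\mathfrak M\subset D^+(M)$.

\begin{proposition}\label{prop:alg}
Given $L$ and $h$, there is $b\geq1$ with the following property. If $\rho\in(\Spf R)^\rig$ and $\rho$ modulo $p$ is $h$-bounded, then $|F(\rho)|\leq p^{-1/b}$ for all $F\in J$.
\end{proposition}
\begin{proof}
By the stability properties, there is a quotient $R_h$ of $R/p$ whose points in finite rings are exactly the $h$-bounded lifts. It suffices to show that $J$ is nilpotent in $R_h$. For this it suffices to show that every local map $R_h\to S=\F'[[s]]$, with $\F'$ finite, kills $J$.

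Let $M_j$ be the resulting representation over $S/s^j$, and set $\mathfrak N=\varprojlim_jD^+(M_j)$. For $j'\geq j$, the cokernel of $D^+(M_{j'})\to D^+(M_j)$ is killed by $\bar\pi^h$. By left exactness and compactness, $\mathfrak N/s^j$ embeds in $D^+(M_j)$ with cokernel killed by $\bar\pi^h$. Since $\mathfrak N$ is $s$-adically complete and has no $s$-torsion, it is free of rank $n$ over $(\mathbf E_L^+\otimes\F')[[s]]$.

The first condition of boundedness gives $\bar\pi^{ph}\mathfrak N\subset\varphi^*\mathfrak N\subset\mathfrak N$. The second shows that $\gamma^{p^{h+i}}-1=(\gamma^{p^h}-1)^{p^i}$ maps each $\bar\pi^{-h}\mathfrak M$ into $\bar\pi^{p^i-h}\mathfrak M$. So it maps $\mathfrak N$ into $\bar\pi\mathfrak N$ once $p^i>h$. Hence $\mathfrak N[1/\bar\pi]$ is an \'etale $\varphi$-module with an action of $\Gal(L_\infty/K)$ which is continuous when $S$ is given the \emph{discrete} topology.

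By Galois descent from $L_\infty$, it defines a morphism $\Spec S\to\mathcal X_n$ extending the given morphism $\Spf S\to\mathcal X_n$. As $S$ is reduced, this factors through $\mathcal X_{n,\mathrm{red}}$. So $J$ maps to zero.
\end{proof}

\subsection{A uniform estimate}

\begin{proposition}\label{prop:unif}
Let $\Omega\subset\mathcal W$ be an affinoid open subgroup. There are $L$ and $h$ such that $\rho$ modulo $p$ is $h$-bounded for every $(\rho,\delta)\in\Ureg$ with weight in $\Omega^n$.
\end{proposition}

We first fix notation. On $\tilde{\mathbf A}^{(0,r]}\subset W(\mathbb C_p^\flat)$ we use the multiplicative norm $|\sum p^j[x_j]|_r=\max_jp^{-j}|x_j|^r$. Let $\Hb_0\subset\Hb$ be the completions of $\mathbf A_L^{(0,r]}[1/p]\subset\tilde{\mathbf A}_L^{(0,r]}[1/p]$ for this norm. Let $\Rc_L^r$ be the Robba ring of $L$ on the interval $(0,r]$.

For $\kappa\in\Omega$, let $\eta_\kappa$ be the character of $G_K$ extending $\kappa$ and trivial on $\varpi$. Choose $L$ large enough that the universal character over $\Omega$ is trivial modulo $p^3$ on $G_L$. The following hold for all sufficiently small $r>0$.
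\begin{enumerate}
\item[(a)] Tate's normalized trace is a bounded, $\Hb_0$-linear, $\Gamma_L$-equivariant projection $\tau\colon\Hb\to\Hb_0$ with $\tau\varphi^{-j}=\psi^j$. On $\Ker\tau$, the operator $\gamma-1$ has an inverse of norm at most $p$ \cite[\S\S8--9]{Col08}.
\item[(b)] For every $\kappa\in\Omega$, the module $D_L^{(0,r]}(\eta_\kappa)$ has a basis $e$ with $\gamma e=u_\kappa e$ and $|u_\kappa-1|_r\leq p^{-2}$.
\item[(c)] For $\kappa\in\Omega$ and $r'\leq r/p$, the operator $\gamma-1$ is bijective on $(\Rc_L^{r'}e)^{\psi=0}$.
\end{enumerate}
For (b), the universal character is overconvergent \cite[\S4.2]{BC08}, and we take a basis which is Galois invariant modulo $p^3$. For (c), apply \cite[Theorem 3.1.1]{KPX14} to the universal character.

We fix such an $r$ which is \emph{irrational}. Then $\Hb_0$ and $\Hb$ are fields, whose value groups meet $p^\Q$ in $p^\Z$. Consequently, for any large $E$, the tensor product norms on $\Hb_0\otimes E$ and $\Hb\otimes E$ are the spectral norms. Both rings are products of fields, indexed by the embeddings in $E$ of the maximal unramified subfield of $L$, and $\gamma$ preserves each factor.

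\begin{proof}[Proof of Proposition \ref{prop:unif}]
Here \emph{bounded} and \emph{uniform} refer to constants depending only on $n$, $\Omega$, $L$ and $r$. In particular, they do not depend on $E$. Let $\Lambda$ be the lattice of $\rho$, and let $D$ be its $(\varphi,\Gamma_L)$-module over the Robba ring of $L$.

\emph{Step 1: $D$ and its filtration descend to $\Rc_L^r$.}
Each graded piece is the module of some $\eta_\kappa$, with $\varphi$ multiplied by a constant. So it has the model given by (b). Let $N$ be an iterated extension of such models, and let $C^{r'}$ be its Herr complex at radius $r'\leq r$. The map $\varphi\colon C^{r'}\to C^{r'/p}$ is injective, and its cokernel is acyclic by (c). It is also homotopic to the restriction map. Hence $C^r$ computes the cohomology of $N$, and the assertion follows by induction on the filtration. Call the model $D^r$.

The comparison $D^r\otimes\tilde{\mathbf B}_\rig^{(0,r']}\cong\Lambda\otimes\tilde{\mathbf B}_\rig^{(0,r']}$ holds for small $r'$ \cite{Ber02}. Applying $\varphi^{-1}$ repeatedly extends it to $r'=r$. Let $\|\cdot\|_{r'}$ be the Galois invariant tensor product norm defined by $\Lambda$ and $|\cdot|_{r'}$. Put $W=D^r\otimes\Hb_0$ and $\widetilde W=D^r\otimes\Hb$, with the norm $\|\cdot\|=\|\cdot\|_r$. We also write $\tau$ for the projection $1\otimes\tau\colon\widetilde W\to W$.

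\emph{Step 2: $\tau$ is bounded on $\widetilde W$, and $\gamma^{p^j}\to1$ uniformly in operator norm on $W$.}
We work over one field factor. Let $W_i$ be the filtration of $W$. Choose a basis $\bar e_i$ of $W_i/W_{i-1}$ as in (b), with $\gamma\bar e_i=u_i\bar e_i$. Scale it by a power of $p$ so that its norm in $\widetilde W_i/\widetilde W_{i-1}$ lies in $[1,p)$.

We construct inductively lifts $e_i\in W_i$ of bounded norm. Given $e_1,\dots,e_{i-1}$, the norm on $\widetilde W_{i-1}$ is uniformly equivalent to the maximum norm in this basis. In particular, $\tau$ is bounded on $\widetilde W_{i-1}$. Take any lift $e\in W_i$ of $\bar e_i$, and take $y\in\widetilde W_{i-1}$ with $\|e-y\|\leq p$.

The operator $\theta=u_i^{-1}\gamma-1$ has norm at most $1$ and commutes with $\tau$. Since $\theta e\in W_{i-1}$, we have $\theta(e-y)\in\widetilde W_{i-1}$, and
\[
\theta(1-\tau)y=-(1-\tau)\theta(e-y)
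\]
is bounded. On $\bigoplus_{j<i}(\Ker\tau)e_j$, the operator $\theta$ is triangular with bounded entries. Its diagonal entries $u_ju_i^{-1}\gamma-1$ have inverses of norm at most $p$, by (a) and (b). So $(1-\tau)y$ is bounded, and we can take $e_i=e-\tau y$. This proves the first assertion.

On $\Hb_0$, the operator $\gamma-1$ is topologically nilpotent. By (b), so are the $u_i\gamma-1$, uniformly. Using the basis $(e_i)$, the same holds for $\gamma-1$ on $W$. The second assertion follows, because $\gamma^{p^j}-1\in(p,\gamma-1)^j$.

\emph{Step 3: reduction modulo $p$.}
Put $M=\Lambda/p$. The norm $\|\cdot\|$ differs by a factor at most $p$ from the norm for which a $\Z_p$-basis of $\Lambda$ is orthonormal. Hence, for $z\in\Lambda\otimes\tilde{\mathbf A}^{(0,r]}$ and $c\in\Z$,
\begin{equation}\label{eq:red}
\|z\|\leq p^{-1}|\bar\pi|^{rc}\quad\Longrightarrow\quad\bar z\in\bar\pi^c(M\otimes\Oc^\flat).
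\end{equation}

By \cite{CC98}, the \'etale $(\varphi,\Gamma_L)$-module of $\Lambda$ has an overconvergent $\mathbf A_L$-basis $(z_i)$. For $j$ large, depending on $\rho$, we have $z_i\in D^{r/p^j}$ and $\|z_i\|_{r/p^j}\leq p$. Write
\[
\varphi^{-j}(z_i)=\sum_{0\leq l<p^j}[\epsilon]^{l/p^j}z_{il},\qquad z_{il}=\psi^j([\epsilon]^{-l}z_i)=\tau\varphi^{-j}([\epsilon]^{-l}z_i).
\]
The $z_{il}$ lie both in $D^r$ and in the integral overconvergent module. So they lie in $\Lambda\otimes\tilde{\mathbf A}^{(0,r]}$. By Step 2 their norms are bounded, independently of $j$. By \eqref{eq:red}, there is a uniform $c$ with $\bar z_{il}\in\bar\pi^{-c}(M\otimes\Oc^\flat)$.

The $\Oc^\flat$-span of the $\bar z_i$ contains $\bar\pi^{c'}(M\otimes\Oc^\flat)$ for some $c'$. If $p^j\geq c'$, then the span of the $\varphi^{-j}(\bar z_i)$ contains $\bar\pi(M\otimes\Oc^\flat)$. Hence so does the span of the $\bar z_{il}$.

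Let $\mathfrak M$ be the $\mathbf E_L^+$-span of the $\bar\pi^c\bar z_{il}$. It satisfies the first condition of boundedness for every $h>c$. By Step 2 and \eqref{eq:red}, we can choose a uniform $h>c$ with $(\gamma^{p^h}-1)\bar z_{il}\in\bar\pi^2(M\otimes\Oc^\flat)$. We may also assume that $\gamma^{p^h}$ is trivial on $\mathbf E_L^+/\bar\pi^2$. Then $(\gamma^{p^h}-1)\mathfrak M\subset\bar\pi\mathfrak M$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:crys}}
By \eqref{eq:dim}, there are $x_1,\dots,x_a\in\mathfrak m_R$ such that $R/(J,x_1,\dots,x_a)$ is artinian. Let $Z$ be an irreducible component of $\Xtri(\bar\rho)$, so $\dim Z=a+dn$. Let $\mathbb U$ be the open unit disc. Consider the map
\[
\pi\colon Z\to\mathbb U^a\times\mathcal W^n\times\mathbb A^1
\]
given by the $x_i$, the weight, and $z=\prod_{i=1}^n(\delta_1\cdots\delta_i)(\varpi)^{-1}$.

We claim that $\pi$ is finite. Fix an affinoid in the target. On its preimage, each factor of $z$ has absolute value at least $1$ by Lemma \ref{lem:slope}, so $\delta$ stays in an affinoid of $\mathcal T^n$. By Propositions \ref{prop:alg} and \ref{prop:unif} and the density of $\Ureg$, the elements of $J$ are bounded there by a constant less than $1$. The same holds for the $x_i$, and hence for $\mathfrak m_R$. So the preimage lies in an affinoid of the Stein space $(\Spf R)^\rig\times\mathcal T^n$. It is therefore affinoid and proper over the given affinoid, which proves the claim.

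Thus $\pi(Z)$ is a hypersurface contained in $|z|\geq1$. Let $\mathbb D\subset\mathbb U^a\times\mathcal W^n$ be a closed polydisc which meets the image of $Z$ and contains a point of algebraic weight. It exists because every component of $\mathcal W$ contains an algebraic character.

On $\mathbb D\times\{|z|\leq p^j\}$, the ideal of the hypersurface is principal. It has a generator $F_j$ equal to $1$ at $z=0$. The quotient $F_{j+1}/F_j$ is a unit with constant term $1$ on this polydisc, so its coefficient of $z^i$ has norm less than $p^{-ij}$. Hence the $F_j$ converge to an entire series $1+\sum_{i\geq1}c_iz^i$ defining the hypersurface over $\mathbb D$. Some $c_i$ is non-zero, and the image of $Z$ contains the locus $c_i\neq0$. Points of algebraic weight are Zariski dense in $\mathbb D$. So $Z$ has a point of algebraic weight.

The map $Z\to\mathbb U^a\times\mathcal W^n$ has discrete fibers. It therefore restricts to a finite map from an affinoid neighborhood $Z_1$ of this point to a small polydisc $\mathbb D_1$. This map is surjective for dimension reasons, and the image of $Z_1\setminus\Ureg$ is a proper Zariski closed subset. For any bound, the points of $\mathbb D_1$ with algebraic weight $(\mathbf k_i)$ and with all gaps $k_{i,\sigma}-k_{i+1,\sigma}$ above that bound are Zariski dense. So we find $(\rho,\delta)\in Z_1\cap\Ureg$ with $\delta_i=x^{\mathbf k_i}\unr(\alpha_i)$ and with gaps as large as we like.

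The $v_p(\delta_i(\varpi))$ are bounded on $Z_1$. So for large gaps the $v_p(\alpha_i)$ are far apart, and $\alpha_i/\alpha_j\notin\{1,q\}$. Since the weights decrease and $H^1(G_K,t^jB_\dR^+)=0$ for $j>0$, the representation $\rho$ is de Rham. It is then potentially semistable \cite{Ber02}. The graded pieces are crystalline, so its inertial type is trivial. The condition on the $\alpha_i$ forces the monodromy operator to vanish. Thus $(\rho,\delta)$ is good crystalline.\qed

\section{Proof of the main theorem}\label{s:main}

\subsection{Generic characters}
Suppose that $p\nmid2n$, and fix $\bar\rho$ and $\Pi_\infty$ as in Theorem \ref{thm:patch}. Enlarge $E$ so that the finitely many irreducible components of $(\Spf R')^\rig$ are geometrically irreducible and have $E$-points. Let $\mathcal Y$ be a finite set consisting of one $E$-point on each.

\begin{proposition}\label{prop:generic}
Let $\chi$ be generic, and let $(\rho,\delta_\chi)\in\Ureg(E)$. Then for some $y\in\mathcal Y$ there is a non-zero continuous $G$-map $I(\chi)\to\Pi(\rho,y)$.
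\end{proposition}
\begin{proof}
Let $Z$ be the component through $(\rho,\delta_\chi)$. It has a smooth $E$-point, so it is geometrically irreducible. By Theorem \ref{thm:crys}, it contains a good crystalline point $z_0$. By Theorems \ref{thm:pd} and \ref{thm:patch}(3), $X_\infty$ has a point above $z_0$.

Since $\Xtri(\bar\rho)$ is smooth at $z_0$, the only component through $z_0$ is $Z$. By Theorem \ref{thm:patch}(2), $X_\infty$ contains $Z\times Z'$ for some component $Z'$ of $(\Spf R')^\rig$. For $y\in\mathcal Y\cap Z'$, the representation $\Pi(\rho,y)$ then contains a $\chi$-eigenvector. We conclude by Theorem \ref{thm:adj}.
\end{proof}

\subsection{Estimates for maps to unitary representations}
Let $\mathcal A$ be the Banach space of functions on $N_0$ given by restricted power series in $\Z_p$-coordinates of the matrix entries. We regard its elements as vectors of $I(\chi)$ supported on $\bar BN_0$. For $s\in T^+$ and $f\in\mathcal A$, we have
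\begin{equation}\label{eq:contract}
f=\chi(s)^{-1}\sum_{\nu\in sN_0s^{-1}\backslash N_0}\nu^{-1}s\,f_\nu,\qquad f_\nu(x)=f(sxs^{-1}\nu).
\end{equation}
The same formula holds whenever all the $f_\nu$ lie in $\mathcal A$. It follows that $\mathcal A$ generates $I(\chi)$ as an $E[G]$-module.

Put $s_0=\diag(p^{n-1},\dots,p,1)$, and choose $m$ with $p^{-m}<|\chi(s_0)|$. Let $\mathcal P\subset\mathcal A$ be the space of polynomials of degree less than $m$. Part (1) of the next lemma is the classical argument of Amice--V\'elu and Vishik, and part (2) is Emerton's.

\begin{lemma}\label{lem:AV}
Let $\Theta\colon I(\chi)\to\Pi$ be a non-zero continuous $G$-map to a unitary Banach representation.
\begin{enumerate}
\item We have $\|\Theta\|_{\mathcal A}\leq|\chi(s_0)|^{-1}\|\Theta\|_{\mathcal P}$. In particular, $\Theta$ is non-zero on $\mathcal P$.
\item There is a monomial $f$ in the functions $\sigma(x_{ij})$ such that $\Theta(f)\neq0$ and $|\chi(s)|\leq|\beta(s)|\leq1$ for all $s\in T^+$. Here $\beta$ is defined by $f(sxs^{-1})=\beta(s)f(x)$.
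\end{enumerate}
\end{lemma}
\begin{proof}
Take $s=s_0$ and $\|f\|\leq1$ in \eqref{eq:contract}. The terms of degree at least $m$ in $f_\nu$ are divisible by $p^m$. Hence
\[
\|\Theta\|_{\mathcal A}\leq|\chi(s_0)|^{-1}\max\bigl(\|\Theta\|_{\mathcal P},\,p^{-m}\|\Theta\|_{\mathcal A}\bigr),
\]
which gives (1).

For (2), give $\sigma(x_{ij})$ the degree $j-i$, and take a monomial $f$ of least degree with $\Theta(f)\neq0$. Then $f_\nu-\beta(s)f$ has smaller degree, so it is killed by $\Theta$. Now \eqref{eq:contract} gives $\|\Theta(f)\|\leq|\chi(s)^{-1}\beta(s)|\,\|\Theta(f)\|$.
\end{proof}

\subsection{Passing to the limit}

\begin{proposition}\label{prop:limit}
Let $\chi_j\to\chi$ be $E$-valued characters, let $\rho_j\to\rho$ be lifts of $\bar\rho$ to $\Oc$, and let $y\in\mathcal Y$. Suppose that there are non-zero continuous $G$-maps $\Theta_j\colon I(\chi_j)\to\Pi(\rho_j,y)$. Then there is a non-zero continuous $G$-map $I(\chi)\to\Pi(\rho,y)$.
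\end{proposition}
\begin{proof}
We may assume that $|\chi_j(s_0)|=|\chi(s_0)|$. Scale $\Theta_j$ so that $\|\Theta_j\|_{\mathcal P}=1$.

Partition $\bar B\backslash G$ into finitely many sets $\bar BN_\alpha g_\alpha$, with $N_\alpha\subset N_0$ compact open, one of the sets being $\bar BN_0$. This identifies $I(\chi)$ and all the $I(\chi_j)$ with the single space $\mathcal C=\bigoplus_\alpha C^{\mathrm{an}}(N_\alpha,E)$. Write $g\cdot_jf$ for the action in $I(\chi_j)$.

For large $i$, let $\mathcal C_i\subset\mathcal C$ be the Banach space of functions which are analytic on the cosets of $s_0^iN_0s_0^{-i}$. By \eqref{eq:contract} and Lemma \ref{lem:AV}(1),
\[
\|\Theta_j\|_{\mathcal C_i}\leq|\chi(s_0)|^{-i-1}\qquad\text{for all }j.
\]
The $\chi_j$ converge as analytic functions on a fixed open subgroup of $T$. So for $f\in\mathcal C$ we have $g\cdot_jf\to g\cdot f$ in some $\mathcal C_i$, uniformly for $g$ in a given compact set.

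Fix $f$, scaled so that every $\Theta_j(f)$ lies in $\Pi_\infty^\circ$. Given $b\geq1$, the two facts above provide one open subgroup of $G$ fixing all the $\Theta_j(f)$ modulo $\varpi_E^b$. These classes are also killed by $\mathfrak m_{R_\infty}^b$. By Theorem \ref{thm:patch}(1), they lie in a finite subset of $\Pi_\infty^\circ/\varpi_E^b$. Hence the sequence $(\Theta_j(f))_j$ is relatively compact in $\Pi_\infty$.

Fix a non-principal ultrafilter, and let $\Theta(f)$ be the limit of this sequence along it. The map $\Theta$ is linear and bounded on each $\mathcal C_i$. It is $G$-equivariant, because $\Theta_j(g\cdot_jf-g\cdot f)\to0$. It takes values in $\Pi(\rho,y)$, because $\rho_j\to\rho$. Finally, $\mathcal P$ is finite-dimensional, so $\|\Theta\|_{\mathcal P}=1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
The implication $(3)\Rightarrow(2)$ is trivial. Since $\varepsilon$ is unitary, $(4)\Rightarrow(1)$ is Lemma \ref{lem:slope}. For $(2)\Rightarrow(1)$, apply Lemma \ref{lem:AV}(2) to the elements $\diag(\varpi,\dots,\varpi,1,\dots,1)$ and to the scalar $\varpi^{-1}$.

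Assume (1). Write $\langle\varepsilon\rangle$ for the pro-$p$ part of $\varepsilon$. For all but countably many $w\in\Z_p$, the character $(\chi_i\langle\varepsilon\rangle^{iw})_i$ is generic, and it has non-negative slope. Letting $w\to0$, we obtain a sequence of generic $E$-valued characters $\chi^{(j)}\to\chi$. By Proposition \ref{prop:exist}, there are $\rho_j\colon G_K\to\GL_n(\Oc)$ with $(\rho_j,\delta_{\chi^{(j)}})\in\Ureg$.

There are finitely many continuous homomorphisms $G_K\to\GL_n(\F)$, and the lifts of each to $\Oc$ form a compact set. So we may assume that all $\rho_j$ lift one $\bar\rho$ and converge to some $\rho$. Then $(\rho,\delta_\chi)\in\Xtri(\bar\rho)$, which proves (4).

Suppose that $p\nmid n$. By Proposition \ref{prop:generic}, after passing to a subsequence, there are non-zero maps $I(\chi^{(j)})\to\Pi(\rho_j,y)$ with $y\in\mathcal Y$ fixed. Proposition \ref{prop:limit} gives a non-zero map from $I(\chi)$ to the admissible unitary representation $\Pi(\rho,y)$. The closure of its image is the completion required in (3).

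Finally, suppose that $p\mid n$. The character $\chi'=(\chi,1)$ for $\GL_{n+1}$ has non-negative slope, and $p\nmid2(n+1)$. So there is a non-zero map $\Theta\colon I(\chi')\to\Pi$ with $\Pi$ admissible and unitary. Let $P=MU$ be the standard parabolic subgroup with $M=\GL_n(K)\times K^\times$, and put $U_0=U(\Oc_K)$. The monoid $M^+$ of elements contracting $U_0$ acts on $\Pi^{U_0}$ by Hecke operators of norm at most $1$.

Let $\Pi'\subset\Pi^{U_0}$ be the subspace on which the central elements of $M^+$ act through $\chi'$. Since $\chi'$ is unitary on the center of $M$, the action on $\Pi'$ extends to a unitary action of $M$. The reduction of its unit ball embeds in $\mathrm{Ord}_P(\Pi^\circ/\varpi_E)$. So $\Pi'$ is admissible by \cite[Theorem 3.3.3]{Eme10}. The factor $K^\times$ acts trivially, so $\Pi'$ is admissible for $\GL_n(K)$.

Extending functions on $M$ to right $U_0$-invariant functions supported on $\bar PU_0$ gives an $M^+$-equivariant map $I(\chi)\to I(\chi')^{U_0}$. Composing with $\Theta$, we get a continuous $\GL_n(K)$-map $I(\chi)\to\Pi'$. To see that it is non-zero, take $f$ as in Lemma \ref{lem:AV}(2) and $s=\diag(\varpi,\dots,\varpi,1)$. Since $|\chi'(s)|=1$, we have $|\beta(s)|=1$. Thus $f$ does not involve the last column, so it comes from $I(\chi)$. This proves (3).\qed

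\begin{thebibliography}{BLGGT14}

\bibitem[BLGGT14]{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty, and R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. \textbf{179} (2014).

\bibitem[BLL26]{BLL26} R. Bartlett, B. V. Le Hung, and B. Levin, \emph{Resolutions of spaces of crystalline representations and modularity}, arXiv:2604.17466.

\bibitem[BCh18]{BCh18} J. Bergdall and P. Chojecki, \emph{An adjunction formula for the Emerton--Jacquet functor}, Israel J. Math. \textbf{223} (2018).

\bibitem[Ber02]{Ber02} L. Berger, \emph{Repr\'esentations $p$-adiques et \'equations diff\'erentielles}, Invent. Math. \textbf{148} (2002).

\bibitem[BB10]{BB10} L. Berger and C. Breuil, \emph{Sur quelques repr\'esentations potentiellement cristallines de $\GL_2(\Q_p)$}, Ast\'erisque \textbf{330} (2010).

\bibitem[BC08]{BC08} L. Berger and P. Colmez, \emph{Familles de repr\'esentations de de Rham et monodromie $p$-adique}, Ast\'erisque \textbf{319} (2008).

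\bibitem[BHS17]{BHS17} C. Breuil, E. Hellmann, and B. Schraen, \emph{Une interpr\'etation modulaire de la vari\'et\'e trianguline}, Math. Ann. \textbf{367} (2017).

\bibitem[BS07]{BS07} C. Breuil and P. Schneider, \emph{First steps towards $p$-adic Langlands functoriality}, J. Reine Angew. Math. \textbf{610} (2007).

\bibitem[CEG+16]{CEG16} A. Caraiani, M. Emerton, T. Gee, D. Geraghty, V. Pa\v{s}k\=unas, and S. W. Shin, \emph{Patching and the $p$-adic local Langlands correspondence}, Camb. J. Math. \textbf{4} (2016).

\bibitem[CC98]{CC98} F. Cherbonnier and P. Colmez, \emph{Repr\'esentations $p$-adiques surconvergentes}, Invent. Math. \textbf{133} (1998).

\bibitem[CM98]{CM98} R. Coleman and B. Mazur, \emph{The eigencurve}, London Math. Soc. Lecture Note Ser. \textbf{254} (1998).

\bibitem[Col08]{Col08} P. Colmez, \emph{Espaces Vectoriels de dimension finie et repr\'esentations de de Rham}, Ast\'erisque \textbf{319} (2008).

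\bibitem[Col10]{Col10} P. Colmez, \emph{La s\'erie principale unitaire de $\GL_2(\Q_p)$}, Ast\'erisque \textbf{330} (2010).

\bibitem[Col12]{Col12} P. Colmez, \emph{Une construction de $B_{\dR}^+$}, Rend. Semin. Mat. Univ. Padova \textbf{128} (2012).

\bibitem[Din19]{Din19} Y. Ding, \emph{Simple $\mathcal L$-invariants for $\GL_n$}, Trans. Amer. Math. Soc. \textbf{372} (2019).

\bibitem[Eme05]{Eme05} M. Emerton, \emph{$p$-adic $L$-functions and unitary completions of representations of $p$-adic reductive groups}, Duke Math. J. \textbf{130} (2005).

\bibitem[Eme07]{Eme07} M. Emerton, \emph{Jacquet modules of locally analytic representations of $p$-adic reductive groups II}, preprint (2007).

\bibitem[Eme10]{Eme10} M. Emerton, \emph{Ordinary parts of admissible representations of $p$-adic reductive groups I}, Ast\'erisque \textbf{331} (2010).

\bibitem[EG23]{EG23} M. Emerton and T. Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Stud. \textbf{215} (2023).

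\bibitem[EGH25]{EGH25} M. Emerton, T. Gee, and E. Hellmann, \emph{An introduction to the categorical $p$-adic Langlands program}, Proc. Sympos. Pure Math. \textbf{112.2} (2025).

\bibitem[Fal03]{Fal03} G. Faltings, \emph{Algebraic loop groups and moduli spaces of bundles}, J. Eur. Math. Soc. \textbf{5} (2003).

\bibitem[FF18]{FF18} L. Fargues and J.-M. Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque \textbf{406} (2018).

\bibitem[GL12]{GL12} A. Genestier and V. Lafforgue, \emph{Structures de Hodge--Pink pour les $\varphi/\mathfrak S$-modules de Breuil et Kisin}, Compos. Math. \textbf{148} (2012).

\bibitem[Ked08]{Ked08} K. S. Kedlaya, \emph{Slope filtrations for relative Frobenius}, Ast\'erisque \textbf{319} (2008).

\bibitem[KPX14]{KPX14} K. S. Kedlaya, J. Pottharst, and L. Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. \textbf{27} (2014).

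\bibitem[Kis06]{Kis06} M. Kisin, \emph{Crystalline representations and $F$-crystals}, Progr. Math. \textbf{253} (2006).

\bibitem[Kis08]{Kis08} M. Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. \textbf{21} (2008).

\bibitem[Kis09]{Kis09} M. Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. \textbf{170} (2009).

\bibitem[Mik26]{Mik26} Y. Mikami, \emph{Geometric properties of the analytic Emerton--Gee stack}, arXiv:2610.38115.

\bibitem[PR05]{PR05} G. Pappas and M. Rapoport, \emph{Local models in the ramified case II. Splitting models}, Duke Math. J. \textbf{127} (2005).

\bibitem[SW26]{SW26} M. Strauch and Z. Wang, \emph{Trianguline representations and locally analytic principal series of $\GL_2(\Q_p)$}, arXiv:2608.05396.

\end{thebibliography}
\end{document}
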